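\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cb}{\overline C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Pf}{\operatorname{Pfaff}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The decomposition of global conformal invariants in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Alexakis' solution of the Deser--Schwimmer conjecture to submanifolds of every dimension and codimension. A natural scalar whose integral over compact submanifolds is conformally invariant is the sum of a local conformal invariant, a divergence and a multiple of the intrinsic Pfaffian. This proves a conjecture of Case, Graham, Kuo, Tyrrell and Waldron, previously known for submanifolds of dimension two and four. Orientation-dependent scalars and indefinite metrics are allowed. We also determine the non-uniqueness of the decomposition, classify the conformal anomalies of submanifolds, and treat manifolds with boundary. The proof does not use Alexakis' theorem, and contains it as the case of codimension zero.
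\end{abstract}
\tableofcontents

\section{Introduction}

Deser and Schwimmer \cite{DS} conjectured, and Alexakis \cite{A4,A} proved, that a scalar Riemannian invariant with conformally invariant integral is the sum of a local conformal invariant, a divergence and a multiple of the Chern--Gauss--Bonnet integrand. We study the same question for integrals over a submanifold, of which the Willmore energy is the first example.

Throughout, $Y^k$ is a submanifold of a Riemannian manifold $(X^n,g)$, with
$$1\le k\le n,\qquad n\ge3,$$
and with oriented tangent and normal bundles. A {\it natural scalar} $P(g)$ on $Y$ is a linear combination of complete contractions of the tangential and normal components of
\begin{equation}\label{contr}
\nabla^{(m_1)}R\otimes\dots\otimes\nabla^{(m_r)}R\otimes
\overline\nabla^{(l_1)}L\otimes\dots\otimes\overline\nabla^{(l_s)}L .
\end{equation}
Here $R$ is the curvature of $g$, $L$ is the second fundamental form, and $\overline\nabla$ is the induced connection. The volume forms of $TY$ and $NY$ may be used in the contractions. Natural vector fields and natural differential operators are defined in the same way. We say that $P$ has {\it weight} $w$ if $P(t^2g)=t^wP(g)$ for constants $t>0$. A {\it local conformal invariant} is a natural scalar with $W(e^{2\phi}g)=e^{-k\phi}W(g)$ for all $\phi\in C^\infty(X)$. The symbols $dA$, $\dv$ and $\Pf$ refer to the induced metric on $Y$, and $\Pf=0$ for odd $k$.

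\begin{theorem}\label{main}
Let $P$ be a natural scalar such that
$$\int_YP(e^{2\phi}g)\,dA_{e^{2\phi}g}=\int_YP(g)\,dA_g$$
for every compact $Y^k\subset(X^n,g)$ and every $\phi\in C^\infty(X)$. Then
\begin{equation}\label{dec}
P=W+\dv T+c\,\Pf ,
\end{equation}
where $W$ is a local conformal invariant, $T$ is a natural vector field tangent to $Y$, and $c$ is a constant. If $P$ does not depend on the orientations, $W$ and $T$ can be chosen not to depend on them.

The term $c\,\Pf$ is unique. The term $W$ is unique exactly up to adding $\dv T'$, where $T'$ is a natural vector field with $T'(e^{2\phi}g)=e^{-k\phi}T'(g)$.
\end{theorem}

The conjecture of Deser and Schwimmer came from the study of conformal anomalies, and we obtain that version too. An {\it anomaly} is a natural linear differential operator $\mathcal A:C^\infty(X)\to C^\infty(Y)$ of weight $-k$ which satisfies the Wess--Zumino condition: for compact $Y$, the expression $\delta_{\omega_1}\int_Y\mathcal A(\omega_2)\,dA$ is symmetric in $\omega_1,\omega_2$. Here $\delta_\omega$ is the derivative along $e^{2t\omega}g$ at $t=0$. The operator $\mathcal A$ may involve normal derivatives.

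\begin{theorem}\label{anom}
For every anomaly $\mathcal A$ there are a local conformal invariant $W$, a constant $c$ and a natural scalar $B$ of weight $-k$ such that, for all compact $Y$,
$$\int_Y\mathcal A(\omega)\,dA=\int_Y\omega\,(W+c\,\Pf)\,dA+\delta_\omega\int_YB\,dA .$$
If $\mathcal A$ does not depend on the orientation of $Y$, one can take $W=0$ and $c=0$ if and only if $\mathcal A(1)$ is the divergence of a natural vector field.
\end{theorem}

Both theorems also hold for nondegenerate submanifolds in any signature; see Subsection \ref{signature}. Theorem \ref{main} has the following consequence.

\begin{corollary}\label{bdry}
Let $P$ be a natural scalar of $n$-manifolds and $P'$ a natural scalar of hypersurfaces. Suppose that $\int_XP+\int_{\partial X}P'$ is conformally invariant for all compact oriented Riemannian $n$-manifolds with possibly empty boundary. Then
$$\int_XP+\int_{\partial X}P'=c\,\chi(X)+\int_XW+\int_{\partial X}W',$$
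where $c$ is a constant and $W$, $W'$ are local conformal invariants of $n$-manifolds and of hypersurfaces, respectively.
\end{corollary}

{\bf Earlier work:} For $k=n$ and orientation-independent $P$, the decomposition (\ref{dec}) is Alexakis' theorem. For $k<n$, Mondino and Nguyen \cite{MN} treated certain integrands without derivatives of $R$ and $L$. Case, Graham, Kuo, Tyrrell and Waldron conjectured (\ref{dec}) for even $k<n$ and orientation-independent $P$ \cite[Conjecture 1.1]{CGKTW}, and proved it for $k=2,4$. They also showed that $W$ need not be unique. Their application, a Gauss--Bonnet formula for renormalized area, has since been obtained by a method which bypasses the conjecture \cite{CKLTY}. Theorem \ref{main} applies in particular to the extrinsic $Q$-curvatures, so it includes the conjecture of Juhl recorded in \cite{CGKTW}.

For $k=n$, cohomological classifications were given by Boulanger \cite{Bo} for anomalies, and by Boulanger, Fran\c cois and Lazzarini \cite{BFL} for global invariants, including orientation-dependent ones. Anomalies of four-dimensional submanifolds were computed in \cite{CHORS}. In dimension $k=n=8$, two local conformal invariants are known to give trivial anomalies \cite{CL}. The last assertion of Theorem \ref{anom} accounts for this phenomenon in general.

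{\bf Outline of the proof:} In Section \ref{fund} we state a fundamental Proposition on a bicomplex of natural forms and derive the results above from it. In Section \ref{reduce} we prove it by an induction on the form degree, assuming three Lemmas. These are proved in Sections \ref{first} and \ref{second}. Some routine facts are left to the Appendix.

{\bf Broad discussion:} The bicomplex and the method of descent are standard in the theory of anomalies \cite{BBH,Bo,BFL}. The difficulty is to compute the cohomology of the conformal variation with coefficients in all polynomials in the curvature. Our main tool is a linear space of metric jets which is preserved by the special conformal transformations and is transverse to the gauge directions in all the orders that we need (Lemma \ref{slice}). It is constructed by inversion and the Fourier transform, in the spirit of the Knapp--Stein intertwining operators. As a module, this space is a sum of two syzygies of finite-dimensional representations, taken from the beginning of their Bernstein--Gelfand--Gelfand resolutions. This property passes to tensor products, so a single application of Kostant's theorem \cite{Ko} handles contractions of every length. In particular we never need a list of the local conformal invariants, and we do not produce one.

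\section{The fundamental Proposition.}\label{fund}

\subsection{Definitions and terminology.}

Indices $a,b$ are tangential, $a',b'$ are normal, and $i,j$ run from $1$ to $n$. Let $\eta$ be the Euclidean metric. Coordinates centered at a point of $Y$ are {\it adapted} if $Y$ is the coordinate subspace $\R^k$, $g(0)=\eta$, and both orientations are positive. Put $G=SO(k)\times SO(n-k)$. Two adapted systems differ by an element of $G$ and a diffeomorphism which preserves $\R^k$ and is tangent to the identity at $0$.

A {\it natural cochain} of bidegree $(p,q)$ is a $p$-form $c(g;\omega_1,\dots,\omega_q)$ on $Y$, alternating and multilinear in $\omega_1,\dots,\omega_q\in C^\infty(X)$, whose components in every adapted system are given by the same polynomials in the Taylor coefficients of $g$ and the $\omega_i$. In suitable adapted coordinates the Taylor coefficients of $g$ are universal polynomials in the tensors in (\ref{contr}) \cite[Theorem 1.1]{GK}. By Weyl's invariant theory \cite{We}, this notion of naturality therefore agrees with that of the Introduction.

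Let $C^{p,q}$ be the space of natural cochains that are unchanged under constant rescalings of $g$. If a Taylor coefficient of degree $\nu$ is given {\it order} $\nu$, these are the cochains of total order $p$. Each $C^{p,q}$ is finite-dimensional. Besides the exterior derivative $d$ we have the differential
$$(\delta c)(\omega_0,\dots,\omega_q)=\pm\sum_i(-1)^i\,\delta_{\omega_i}c(\omega_0,\dots,\widehat{\omega_i},\dots,\omega_q).$$
With the usual signs, $C$ is a graded commutative algebra and $d,\delta$ are anticommuting derivations of square zero. An element of $C^{p,0}$ is conformally invariant if and only if it is $\delta$-closed.

Let $\omega\in C^{0,1}$ be the cochain which restricts a function to $Y$. Let $\Cb\subset C$ be the sub-bicomplex of cochains that vanish when one argument is constant. Then
$$C=\Cb\oplus\omega\,\Cb,\qquad \delta\omega=0,\qquad d\omega\in\Cb^{1,1}.$$

{\it Basic forms.} Take an orthonormal coframe $\theta^a$ of $Y$ and an orthonormal normal frame. Consider the $2$-forms $R_{ij}=\frac12R_{ijab}\theta^a\wedge\theta^b$ and the $1$-forms $L_{aa'}=L_{aba'}\theta^b$. A {\it basic form} is a linear combination of products of these forms, in which the tangential indices are contracted with the metric and the normal indices with an $SO(n-k)$-invariant tensor. Let $\cP^m\subset\Cb^{m,0}$ be the space of basic $m$-forms, with $\cP^0=\R$, and put
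$$\cP[d\omega]=\bigoplus_{q,m\ge0}(d\omega)^q\wedge\cP^m .$$
We write $R^\circ$ for the Weyl tensor of $g$ and $L^\circ$ for the trace-free part of $L$. The next three Lemmas are proved in the Appendix.

\begin{lemma}\label{basic}
{\rm(a)} A basic form is unchanged if $(R,L)$ is replaced by $(R^\circ,L^\circ)$, by an algebraic identity in these tensors. Hence it is conformally invariant.

{\rm(b)} $d\cP^m\subset\cP^{m+1}$.

{\rm(c)} Suppose that a cochain of bidegree $(p,q)$ and order $p$ depends only on the first derivatives of the $\omega_i$ and on the undifferentiated tensors $(R,L)$, or $(R^\circ,L^\circ)$. If it is $O(k)$-equivariant, it lies in $(d\omega)^q\wedge\cP^{p-q}$.
\end{lemma}

\begin{lemma}\label{euler}
For even $k$ there are cochains $e_q\in\Cb^{k-q,q}$, $0\le q\le k/2$, with
$$e_0=\Pf dA,\qquad \delta e_q+de_{q+1}=0\quad(q<k/2),\qquad\delta e_{k/2}=0,\qquad d\omega\wedge e_1=0 .$$
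The cochain $e_{k/2}$ is nonzero, changes sign with the orientation of $Y$, and involves no curvature.
\end{lemma}

We put $e^{k-q,q}=e_q$ in these cases, and $e^{p,q}=0$ in all others.

\begin{lemma}\label{parts}
A natural cochain of bidegree $(k,q)$, $q\ge1$, whose integral over every compact $Y$ vanishes is $d$ of a natural cochain. If the former lies in $C$, the latter can be chosen in $C$.
\end{lemma}

We can now state the fundamental Proposition.

\begin{proposition}\label{prop}
Let $\alpha\in\Cb^{p,q}$ with $p+q\ge k-1$. Assume either that $p=k$ and $\delta\alpha\in dC^{k-1,q+1}$, or that $p<k$ and $d\delta\alpha=0$. Then
$$\alpha=\alpha'+d\beta+c\,e^{p,q},\qquad\delta\alpha'=0,$$
with $\alpha'\in\Cb^{p,q}$, $\beta\in\Cb^{p-1,q}$ and $c\in\R$. If $q\ge1$, we may take
$$\alpha'\in\delta\Cb^{p,q-1}+(d\omega)^q\wedge\cP^{p-q}.$$
\end{proposition}

\subsection{The main results follow from Proposition \ref{prop}.}

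{\it Proof of Theorem \ref{main}:} Split $P$ into parts $P_w$ of weight $w$. Constant rescalings show that $\int_YP_w\,dA=0$ for $w\ne-k$, and then $\int_YP_{-k}\,dA$ is conformally invariant. By Lemma \ref{parts}, $\delta_\omega(P_w\,dA)=d\gamma_w(\omega)$ for each $w$, with $\gamma_w$ natural. Taking $\omega=1$ shows that $P_w$ is a divergence when $w\neq-k$. Proposition \ref{prop}, applied to $P_{-k}\,dA\in\Cb^{k,0}$, gives (\ref{dec}). The claim about orientations follows by averaging over them.

For uniqueness, integrate (\ref{dec}) over an equatorial $S^k\subset S^n$. This pair is locally conformal to $\R^k\subset\R^n$, so $W$ vanishes on it, and $c\,\Pf$ is determined. Next suppose that a local conformal invariant satisfies $W\,dA=d\tau$ with $\tau$ natural. We may assume $\tau\in\Cb^{k-1,0}$. Since $d\delta\tau=0$, Proposition \ref{prop} gives $\tau=\tau'+d\beta$ with $\delta\tau'=0$. The vector field $T'$ dual to $\tau'$ has the required transformation law, and $W=\dv T'$. Conversely, the divergence of any such $T'$ is a local conformal invariant. $\Box$

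\medskip
{\it Proof of Theorem \ref{anom}:} Let $\alpha=\mathcal A\,dA\in C^{k,1}$. By Lemma \ref{parts}, $\delta\alpha\in dC$. Write $\alpha=\alpha_1+\omega\alpha_0$ with $\alpha_0,\alpha_1\in\Cb$. Comparing the terms with undifferentiated $\omega$ gives $\delta\alpha_0\in d\Cb$. Hence $\alpha_0=(W_0+c\,\Pf)\,dA+d\beta$ by Proposition \ref{prop}, where $W_0$ is a local conformal invariant.

Now $\delta(\omega W_0\,dA)=0$, and $\delta(\omega e_0)=-d(\omega e_1)$ by Lemma \ref{euler}. Therefore
$$\alpha-\omega(W_0+c\,\Pf)\,dA+d(\omega\beta)=\alpha_1+d\omega\wedge\beta\in\Cb^{k,1}$$
satisfies the hypothesis of Proposition \ref{prop}. Modulo $\delta\Cb^{k,0}+dC$, it is thus equal to $d\omega\wedge\varphi$ with $\varphi\in\cP^{k-1}$. Finally,
$$d\omega\wedge\varphi=d(\omega\varphi)+\omega\,d\varphi,$$
and $d\varphi$ is conformally invariant by Lemma \ref{basic}. This proves the first claim, with $W\,dA=W_0\,dA+d\varphi$.

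If $W=0$ and $c=0$, then $\alpha\in\delta\Cb^{k,0}+dC$ by Lemma \ref{parts}, and evaluation on the constant $1$ shows that $\mathcal A(1)$ is a divergence. Conversely, let $\mathcal A(1)$ be a divergence. Then so is $W+c\,\Pf$. By Theorem \ref{main}, $c\,\Pf=0$ and $W\,dA=d\tau'$ with $\delta\tau'=0$. Modulo $\delta\Cb^{k,0}+dC$ we get
$$\alpha\equiv\omega\,d\tau'\equiv d\omega\wedge\tau'\equiv d\omega\wedge\varphi',\qquad\varphi'\in\cP^{k-1},$$
where the last step is Proposition \ref{prop}. If $\mathcal A$ is independent of the orientation of $Y$, reversing that orientation changes the sign of $\alpha$ and fixes $d\omega\wedge\varphi'$. Hence $\alpha\equiv0$. $\Box$

\medskip
{\it Proof of Corollary \ref{bdry}:} Theorem \ref{main} with $k=n$ gives $P=W+\dv T+c_1\Pf$. By the divergence theorem and Chern's formula for manifolds with boundary \cite{Ch}, the given functional equals $c_2\chi(X)+\int_XW+\int_{\partial X}P''$, with $P''$ a natural scalar of hypersurfaces. So $\int_{\partial X}P''$ is conformally invariant.

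Every compact co-oriented hypersurface is a boundary component of a collar, and a conformal factor can be cut off near the other component. Thus Theorem \ref{main} with $k=n-1$ applies to $P''$. Its Pfaffian term occurs only for odd $n$, and then contributes a multiple of $\chi(\partial X)=2\chi(X)$. $\Box$

\section{Proof of Proposition \ref{prop}: reduction to three Lemmas.}\label{reduce}

By Lemma \ref{basic}, $\cP[d\omega]$ is a sub-bicomplex of $\Cb$ on which $\delta$ vanishes. Let $Q=\Cb/\cP[d\omega]$. The first Lemma is a version, for submanifolds, of Gilkey's theorem on closed natural forms \cite{Gi} and of the covariant Poincar\'e lemma; see \cite{BBH}.

\begin{lemma}\label{LA}
For $p<k$ and $q\ge0$, every $d$-closed element of $Q^{p,q}$ is $d$-exact in $Q$.
\end{lemma}

\begin{lemma}\label{LB}
For $q\ge1$ and $p+q\ge k-1$, every $\delta$-closed element of $\Cb^{p,q}$ lies in
$$\delta\Cb^{p,q-1}+(d\omega)^q\wedge\cP^{p-q},$$
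up to a multiple of $e_{k/2}$ when $p=q=k/2$.
\end{lemma}

\begin{lemma}\label{LC}
$\cP[d\omega]\cap\delta\Cb=0$.
\end{lemma}

{\it Proof that Proposition \ref{prop} follows from these Lemmas:} We first show that the hypothesis implies
\begin{equation}\label{hypQ}
\delta\alpha\in dQ^{p-1,q+1}\quad\text{in }Q .
\end{equation}
For $p<k$ this is Lemma \ref{LA}. For $p=k$, write
$$\delta\alpha=d(\gamma+\omega\gamma')=d\gamma+d\omega\wedge\gamma'-\omega\,d\gamma',\qquad\gamma,\gamma'\in\Cb .$$
As $\delta\alpha\in\Cb$, we have $d\gamma'=0$. By Lemma \ref{LA}, $\gamma'$ lies in $d\Cb+\cP[d\omega]$, and hence so does $d\omega\wedge\gamma'$. This gives (\ref{hypQ}).

We now derive the conclusion from (\ref{hypQ}) by induction on $p$, with $p+q$ fixed. Write $\delta\alpha=d\gamma$ in $Q$, with $\gamma\in\Cb^{p-1,q+1}$; if $p=0$ then $\gamma=0$. We have $d\delta\gamma=0$ in $Q$, so $\gamma$ satisfies (\ref{hypQ}) by Lemma \ref{LA}. Since $q+1\ge1$, the inductive assumption gives
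$$\gamma=\delta\beta+d\beta'+c\,e^{p-1,q+1}\quad\text{in }Q,$$
where we take $c=0$ if $e^{p-1,q+1}=0$. By Lemma \ref{euler}, the cochain $\alpha'=\alpha+d\beta+c\,e^{p,q}$ is $\delta$-closed in $Q$. In other words $\delta\alpha'\in\cP[d\omega]$, and so $\delta\alpha'=0$ by Lemma \ref{LC}. If $q\ge1$, Lemma \ref{LB} gives the remaining claim. $\Box$

\section{Proof of Lemma \ref{LA}.}\label{first}

\subsection{Leading terms and syzygies.}

For $\nu\ge1$ consider the following spaces on $\R^n$, whose elements are given order $\nu$:
\begin{itemize}
\item $H_\nu$, the symmetric $2$-tensors whose coefficients are homogeneous polynomials of degree $\nu$;
\item $\fw_\nu$, the homogeneous polynomials of degree $\nu$;
\item $\fd_\nu$, the homogeneous polynomial vector fields of degree $\nu+1$ that are tangent to $\R^k$.
\end{itemize}
Let $H,\fw,\fd$ be the direct sums over $\nu\geq1$, and put $\cM=H/\cL_\fd\eta$, where $\cL$ is the Lie derivative. All duals are graded duals, and a dual space carries the same orders as the original. We write $\R[\cM]=\Sym\cM^*$ and $\Lambda^p=\Lambda^p(\R^k)^*$.

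Write $g=\eta+h$. The {\it length} of a cochain is the lowest degree in $h$ that occurs in it, and the part of that degree is its {\it leading term}.

\begin{lemma}\label{leading}
Taking leading terms identifies the graded space of $\Cb^{p,q}$, filtered by length, with the order $p$ part of $(\R[\cM]\otimes\Lambda^q\fw^*\otimes\Lambda^p)^G$.
\end{lemma}

{\it Proof:} Choose a graded $G$-invariant complement $H'$ of $\cL_\fd\eta$ in $H$. For $\xi$ and $h'$ formal series in $\fd$ and $H'$, the order $\nu$ part of $(\exp\xi)^*(\eta+h')$ is $\cL_{\xi_\nu}\eta+h'_\nu$ plus a nonlinear polynomial in components of lower order. The map $\xi\mapsto\cL_\xi\eta$ is injective on $\fd$.

Solving order by order, we see that every jet $\eta+h$ is uniquely of the form $(\exp\xi)^*(\eta+h')$. Here $\xi=O(h)$ and $h'$ are polynomial in $h$, and $h'$ is the projection of $h$ to $H'$ up to nonlinear terms. So natural cochains correspond bijectively, by restriction, to $G$-equivariant polynomial cochains on $H'\cong\cM$. The correspondence preserves leading terms. $\Box$

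\medskip
Let $S=\R[\zeta_1,\dots,\zeta_k]$ and $\widehat S=\R[\zeta_1,\dots,\zeta_n]$, with each $\zeta_i$ of order $1$. Thus $\widehat S$ is a free $S$-module. On a tensor product of $S$-modules, the $\zeta_a$ act as derivations. We write $\Tor_q(N)$ for $\Tor^S_q(N,\R)$. This is the homology of the Koszul complex $\Lambda^\bullet\R^k\otimes N$, in which $\R^k$ has order $1$.

Suppose that $N$ is an {\it $m$-th syzygy} of $E$, that is, there is an exact sequence $0\to N\to F_{m-1}\to\dots\to F_0\to E\to0$ with free $F_i$. The tensor product of a free module with any module $N'$ is free. Hence
\begin{equation}\label{shift}
\Tor_q(N\otimes N')\cong\Tor_{q+m}(E\otimes N')\qquad(q\ge1).
\end{equation}
All our sequences preserve order and are $O(k)\times O(n-k)$-equivariant, so the same holds for (\ref{shift}).

\subsection{The Koszul complex of the exterior derivative.}

We identify a linear functional on polynomials with its symbol. For instance, $t\in S^2\R^n\otimes\widehat S$ acts on $h$ by $t_{ij}(\partial)h_{ij}(0)$. Then $\cM^*$ consists of the symbols that annihilate $\cL_\xi\eta$ for all polynomial fields $\xi$ tangent to $\R^k$. (Every constant tensor has this form.) It is an $S$-module, and there is an exact sequence
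$$0\to V'\to\cM^*\to U'\to0 .$$
Here $V'=\{t:\zeta_it_{ij}=0\}$ consists of the symbols annihilating $\cL_\xi\eta$ for every $\xi$. The quotient is $U'=I'\otimes\R^{n-k}$, where $I'\subset S$ is the annihilator of the affine functions, and a polynomial of degree $\nu+1$ is given order $\nu$. Indeed, for $t\in\cM^*$ the number $t(\cL_\xi\eta)$ depends only on the normal component of $\xi$ along $\R^k$. The normal components of Killing fields are exactly the affine ones.

The lowest parts of these modules are $V'_2$ and $U'_1$. They are spanned by the components of the linearizations $\dot R$ and $\dot L$ of $R$ and $L$. We have exact sequences
\begin{equation}\label{resR}
\begin{gathered}
0\to V'\to S^2\R^n\otimes\widehat S\to\R^n\otimes\widehat S\to E_V\to0,\\
0\to U'\to S\otimes\R^{n-k}\to E_U\to0,\qquad
0\to\fw^*\to\widehat S\to\R\to0 .
\end{gathered}
\end{equation}
Here $E_V$ is dual to the Killing fields of $\R^n$, and $E_U$ is dual to the affine maps $\R^k\to\R^{n-k}$. Both lie in orders $-1$ and $0$. Their order $0$ parts are $\Lambda^2\R^n$ and $\R^k\otimes\R^{n-k}$.

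On leading terms, $d$ acts as $d_0=\sum_adx^a\zeta_a$. Refine the filtration by length using the number of factors from the submodule $V'$. The associated graded complex is then the sum, over $r,s,q$, of the complexes formed by the $G$-invariants in
$$N_p\otimes\Lambda^p,\qquad N=\Sym^rV'\otimes\Sym^sU'\otimes\Lambda^q\fw^*,$$
with differential $d_0$. Put $m=2r+s+q$. This is the lowest possible order in $N$, so the complex vanishes for $p<m$.

By Lemma \ref{basic}(c), the leading terms of $\cP[d\omega]$ in this complex are precisely the $O(k)$-invariant elements of degree $p=m$. They form a subcomplex concentrated in one degree. In particular
\begin{equation}\label{closed}
d_0\,\varphi(\dot R,\dot L)=0\quad\text{in }\Sym V'\otimes\Sym U'\otimes\Lambda^\bullet
\end{equation}
for every basic form $\varphi$.

Let $p<k$. The $d_0$-cohomology at $N_p\otimes\Lambda^p$ is the order $k$ part of $\Tor_{k-p}(N)$, tensored with $\Lambda^k$. Since $N$ is a direct summand of the corresponding tensor product, (\ref{shift}) and (\ref{resR}) show that $\Tor_{k-p}(N)$ is a direct summand of $\Tor_{k-p+m}(E)$, where $E=E_V^{\otimes r}\otimes E_U^{\otimes s}$. The latter space lies in orders at most $k-p+m$. So there is no cohomology for $m<p<k$.

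For $p=m<k$, the cohomology embeds $O(k)$-equivariantly in the order $0$ part of $E$, since the two factors $\Lambda^k$ cancel. This part consists of tensors with at most $2r+s<k$ tangential indices. By Weyl's theorem, its $SO(k)$-invariants are $O(k)$-invariant.

Thus all the cohomology in degrees below $k$ comes from $\cP[d\omega]$, and the graded complex of $Q$ is exact in those degrees. The filtration is finite in each bidegree, so Lemma \ref{LA} follows. $\Box$

\section{Proof of Lemmas \ref{LB} and \ref{LC}.}\label{second}

\subsection{An invariant linear slice.}

Let $\cN=H/(\cL_\fd\eta+\fw\eta)$ be the space of linearized conformal jets of the pair $(X,Y)$. Let $\cN''$ be its quotient by the classes of $\cL_\xi\eta$ for all polynomial fields $\xi$ vanishing to second order, and let $\cN'$ be the kernel of $\cN\to\cN''$. As $n\ge3$, the conformal Killing fields vanishing to second order at $0$ are spanned by
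$$\kappa_i=|x|^2\partial_i-2x_i\sum_jx_j\partial_j,\qquad\cL_{\kappa_i}\eta=-4x_i\eta .$$
Therefore $\cN'$ is the space of normal components along $\R^k$ of the fields $\xi$, taken modulo $|x|^2\R^{n-k}$. The duals of $\cN''$ and $\cN'$ are the $S$-modules
$$V=\{t\in V':t_{ii}=0\},\qquad U=I\otimes\R^{n-k}\subset U',$$
where $I\subset S$ is the annihilator of $1,x_1,\dots,x_k,|x|^2$. The lowest parts $V_2$ and $U_1$ are spanned by the components of $\dot R^\circ$ and $\dot L^\circ$. Put $\Sigma=V\oplus U$.

The commuting fields $\kappa_i$ act on $H$ by $\kappa_i\cdot h=\cL_{\kappa_i}h+4x_ih$.

\begin{lemma}\label{slice}
There is an order-preserving linear map $\Phi:\Sigma\to H$ such that:

{\rm(a)} $\Phi$ is $O(n)$-equivariant on $V$ and $O(k)\times O(n-k)$-equivariant on $U$, and $\Phi(\zeta_a\sigma)=\kappa_a\cdot\Phi(\sigma)$;

{\rm(b)} it induces isomorphisms $V_\nu\to\cN''_\nu$ for $\nu<n$;

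{\rm(c)} it maps $U$ into $\cN'$, and induces isomorphisms $U_\nu\to\cN'_\nu$ for $\nu\le k$.
\end{lemma}

{\it Proof:} Let $\iota(x)=x/|x|^2$ be the inversion; it interchanges $\partial_i$ and $\kappa_i$. On symmetric $2$-tensors put $Jh=|x|^4\iota^*h$. Then $J$ is an involution, $J\eta=\eta$, and $J(\partial_ih)=\kappa_i\cdot Jh$.

{\it Definition on $V$.} For $t\in V_\nu$, where $\nu\ge2$, put
$$\psi=t(\partial)\log|x|,\qquad\Phi(t)=J\psi .$$
The equivariance is clear, but we must check that $J\psi$ is a polynomial. Let $z=x/|x|^2$. Since $\partial_i\log|x|=z_i$ and $\partial_iz_j=|z|^2\delta_{ij}-2z_iz_j$, every derivative of $\log|x|$ of positive order is a polynomial in $z$.

Set $u_j=\partial t_{ij}/\partial\zeta_i$. Then $\zeta_it_{ij}=0$, and $\zeta_ju_j=0$ because $t$ is trace-free. The vector field $x\log|x|$ is a gradient. Commuting $x_i$ past the derivatives therefore gives
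$$x_i\psi_{ij}=-u_j(\partial)\log|x|,\qquad x_ix_j\psi_{ij}=\frac{\partial u_j}{\partial\zeta_j}(\partial)\log|x| .$$
When $\nu=2$ the last expression is a constant multiple of $\log|x|$, and it vanishes because the left side is homogeneous. So $\psi$, $\psi x$ and $x^T\psi x$ are polynomials in $z$. The value of $J\psi$ at $z$ is
$$(1-2zx^T)\,\psi\,(1-2xz^T)=\psi-2z(\psi x)^T-2(\psi x)z^T+4(x^T\psi x)\,zz^T,$$
which is a homogeneous polynomial of degree $\nu$.

{\it Proof of (b).} The two spaces have equal dimension, so it suffices to prove injectivity. Suppose that $\Phi(t)$ is zero in $\cN''_\nu$. Applying $J$ gives
$$t(\partial)\log|x|=\cL_\xi\eta+f\eta\quad\text{on }\R^n\setminus0,$$
where $\xi$ and $f$ are smooth and homogeneous of degrees $1-\nu$ and $-\nu$. Since $\nu<n$, all the derivatives involved are locally integrable, and the identity holds in the sense of tempered distributions on $\R^n$. Away from the origin, the Fourier transform of $\log|x|$ is a nonzero multiple of $|\zeta|^{-n}$. Hence, for some $c\ne0$,
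$$c\,|\zeta|^{-n}t_{ij}(\zeta)=\zeta_i\widehat\xi_j+\zeta_j\widehat\xi_i-\sqrt{-1}\,\widehat f\,\delta_{ij}\qquad(\zeta\ne0).$$
Contract with $t_{ij}(\zeta)$, which is transverse and trace-free. We obtain $|t(\zeta)|^2=0$.

{\it Definition on $U$.} Write an element of $U_\nu$ as $t=(t_{a'})$, with $t_{a'}\in I$ of degree $\nu+1$. Put
$$\xi_t=\sum_{a'}t_{a'}(\cL_{\kappa_1},\dots,\cL_{\kappa_k})\big(\log|x|\,\partial_{a'}\big).$$
Since $\kappa_a(\log|x|)=-x_a$, this is a polynomial field plus $\log|x|\sum t_{a'}(\cL_\kappa)\partial_{a'}$. The last sum is the inversion of $\sum t_{a'}(\partial)\kappa_{a'}$. As functions of $x_1,\dots,x_k$, the coefficients of $\kappa_{a'}$ lie in the space annihilated by $I$, so this sum vanishes.

Thus $\xi_t$ is a polynomial field of degree $\nu+1$. Let $\Phi(t)$ be the trace-free part of $\cL_{\xi_t}\eta$. The trace-free part of $\cL_\xi\eta$ depends on $\xi$ in a conformally equivariant way, so (a) holds.

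{\it Proof of (c).} Again it suffices to prove injectivity. Suppose that the normal component of $\xi_t$ along $\R^k$ lies in $|x|^2\R^{n-k}$. Then the normal component of $\iota^*\xi_t=-\sum t_{a'}(\partial)(\log|x|\,\kappa_{a'})$ along $\R^k\setminus0$ is constant. That is, each
$$t_{a'}(\partial)\big(|x|^2\log|x|\big)$$
is constant on $\R^k\setminus0$. Since $\nu\le k$, the derivatives of $|x|^2\log|x|$ of order at most $\nu+1$ are locally integrable on $\R^k$, so this also holds in the sense of distributions. Away from the origin, the Fourier transform of $|x|^2\log|x|$ is a nonzero multiple of $|\zeta|^{-k-2}$. Hence $t=0$. $\Box$

\subsection{Restriction to the slice.}

Let $\fl\subset\fw_1$ be the span of $x_1,\dots,x_k$. Let $K^{p,q}$ be the order $p$ part of
$$(\R[\Sigma]\otimes\Lambda^q\fl^*\otimes\Lambda^p)^G .$$
We give $K^{p,\bullet}$ the differential dual to that of the Koszul complex $\Lambda^\bullet\R^k\otimes\Sym\Sigma$, multiplied by $\frac12$ and with the sign convention of $\delta$. Define $\rho:\Cb^{p,q}\to K^{p,q}$ by evaluating a cochain at the origin, on the metrics $\eta+\Phi(\sigma)$ and on functions in $\fl$.

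\begin{lemma}\label{restrict}
For each $p\le k$, the map $\rho$ is a chain map and induces an isomorphism on $\delta$-cohomology.
\end{lemma}

{\it Proof:} For $g=\eta+\Phi(\sigma)$, Lemma \ref{slice}(a) gives the exact identity
$$\cL_{\kappa_a}g=\Phi(\zeta_a\sigma)-4x_ag .$$
The flow of $\kappa_a$ preserves $\R^k$ and is tangent to the identity at $0$. By naturality of a cochain $c$, at the origin we have
\begin{multline*}
2\,\delta_{x_a}c(g;x_{b_1},\dots,x_{b_q})=\frac{d}{dt}\Big|_{t=0}c\big(g+t\Phi(\zeta_a\sigma);x_{b_1},\dots,x_{b_q}\big)\\
+\sum_ic\big(g;x_{b_1},\dots,\kappa_a(x_{b_i}),\dots,x_{b_q}\big).
\end{multline*}
Since $\kappa_a(x_b)=\kappa_b(x_a)$, the last sum disappears on alternating over $a,b_1,\dots,b_q$. So $\rho$ is a chain map.

Filter both complexes by length plus $q$. On the graded complex of $K$ the differential is zero. On the graded complex of $\Cb$, described by Lemma \ref{leading}, it is the Koszul differential of the linear map
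$$\fw\to\cM,\qquad\omega\mapsto2\omega\eta .$$
The kernel of this map is $\fl$, because $\kappa_i$ is tangent to $\R^k$ only for $i\le k$. Its cokernel is $\cN$. The cohomology of the graded complex is therefore the order $p$ part of $(\R[\cN]\otimes\Lambda^q\fl^*\otimes\Lambda^p)^G$. On it, $\rho$ induces the pull-back by $\Sigma\to\cN$.

The coefficients have order $p-q\le k$. By Lemma \ref{slice}, the pull-back is bijective except possibly when $p=k=n$ and $q=0$. In that case $\R[\cN]_n$ and $\R[\Sigma]_n$ can differ only in their linear parts, which are both isomorphic to $V_n$ as $SO(n)$-modules. But $V_n$ has no invariant vector. If $t$ were one, then for $\zeta\neq0$ the tensor $t(\zeta)$ would be a trace-free, $SO(n-1)$-invariant symmetric form on $\zeta^\perp$, hence zero. So the pull-back is bijective on invariants in this case too.

The filtrations are finite, and the Lemma follows. $\Box$

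\medskip
We shall need the values of $R^\circ$ and $L^\circ$ on the slice. By Lemma \ref{slice}, at the origin they are
\begin{equation}\label{values}
L^\circ=l,\qquad R^\circ=w+\mathcal Q(l,l).
\end{equation}
Here $w$ is an $O(n)$-equivariant isomorphism from $V_2$ onto the algebraic Weyl tensors, and $l$ is an $O(k)\times O(n-k)$-equivariant isomorphism from $U_1$ onto $S^2_0\R^k\otimes\R^{n-k}$. The map $\mathcal Q$ is bilinear and $O(k)\times O(n-k)$-equivariant. The space $U_2$ does not contribute to $R^\circ$, since its image in $\cN''$ is zero.

\subsection{Proof of Lemma \ref{LB}.}

The complex $K$ splits according to the degrees $r$ and $s$ in $V$ and $U$. The cohomology of the $(r,s)$ summand in bidegree $(p,q)$ is
\begin{equation}\label{hom}
\operatorname{Hom}_G\big(\Tor_q(\Sym^rV\otimes\Sym^sU)_p,\ \Lambda^p\big),
\end{equation}
where the subscript $p$ denotes the order. Dualizing the conformal Killing operator, and the inclusion of $\operatorname{span}(1,x_a,|x|^2)$ in the polynomials, gives exact sequences
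$$0\to V\to S_0^2\R^n\otimes\widehat S\to\R^n\otimes\widehat S\to F_V\to0,\qquad
0\to U\to S\otimes\R^{n-k}\to F_U\to0 .$$
Here $F_V$ is dual to the conformal Killing fields of $\R^n$. Both $F_V$ and $F_U$ are representations of $O(k+1,1)\times O(n-k)$:
$$F_V\cong\Lambda^2(\R^{k+1,1}\oplus\R^{n-k}),\qquad F_U\cong\R^{k+1,1}\otimes\R^{n-k}.$$
In terms of the grading $\fg=\mathfrak{so}(k+1,1)=\fg_{-1}\oplus\fg_0\oplus\fg_1$, the $\zeta_a$ act as a basis of the translations $\fg_1$. The order is the eigenvalue of the grading element, and $\fg_0=\mathfrak{so}(k)\oplus\R$.

Put $m=2r+s$ and $F=F_V^{\otimes r}\otimes F_U^{\otimes s}$. As $q\ge1$, (\ref{shift}) shows that the module $\Tor_q$ in (\ref{hom}) is a direct summand of
$$\Tor_{q+m}(F)=H_{q+m}(\fg_1;F).$$

We use the following consequence of Kostant's theorem \cite{Ko}. For an irreducible finite-dimensional complex $\fg$-module $F_0$, the highest weights of the $\fg_0$-constituents of $H_\bullet(\fg_1;F_0)$ lie in the shifted Weyl group orbit of the highest weight of $F_0$. In particular, if $F_0$ is nontrivial, this homology has no constituent in common with $H_\bullet(\fg_1;\mathbb C)=\Lambda^\bullet\fg_1\otimes\mathbb C$.

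Now $\Lambda^p$, placed in order $p$, is the $\fg_0$-module $\Lambda^p\fg_1$. Hence only $F^\fg\otimes\Lambda^{q+m}\fg_1$ can contribute to (\ref{hom}). Comparing orders, we find that (\ref{hom}) vanishes unless
$$p=q+2r+s .$$
In that case the coefficients have the least possible order, so they are polynomials in $w$ and $l$ alone.

Moreover, $F$ is a sum of tensor representations of $O(k+1,1)$ of rank at most $m<k$. So $O(k)$ acts trivially on $F^\fg$, by Weyl's theorem. There are now two cases.

{\it Case $2p\ne k$.} Every $SO(k)$-equivariant endomorphism of $\Lambda^p$ is a scalar. Thus $O(k)$ acts trivially on (\ref{hom}), and each class has an $O(k)$-equivariant representative $c(w,l)$. By (\ref{values}), this is the image under $\rho$ of the natural cochain
$$c\big(R^\circ-\mathcal Q(L^\circ,L^\circ),L^\circ\big),$$
evaluated on the tangential first derivatives of the $\omega_i$. By Lemma \ref{basic}(c), that cochain lies in $(d\omega)^q\wedge\cP^{p-q}$.

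{\it Case $2p=k$.} The hypothesis $p+q\ge k-1$ gives $m=p-q\le1$. If $m=1$, then $F=F_U$ has no $\fg$-invariants. If $m=0$, then (\ref{hom}) is $\operatorname{End}_{SO(k)}\Lambda^{k/2}$. This space is spanned by the identity and the Hodge star, that is, by $\rho((d\omega)^{k/2})$ and $\rho(e_{k/2})$.

In both cases Lemma \ref{restrict} completes the proof. $\Box$

\subsection{Proof of Lemma \ref{LC}.}

Let $0\ne\alpha\in(d\omega)^q\wedge\cP^{p-q}$. We may assume $q\ge1$, since otherwise there is nothing to prove. By Lemma \ref{basic}(a) and (\ref{values}), $\rho(\alpha)$ is a nonzero $O(k)$-equivariant polynomial in $w$ and $l$. Choose a nonzero component $\psi$ of it, of degrees $(r,s)$. The algebraic statement in Lemma \ref{basic}(c) gives
$$\psi=(d\omega)^q\wedge\varphi(w,l)$$
for a basic form $\varphi$. Since $K$ splits by these degrees, it suffices to find a cycle in the dual complex that pairs nontrivially with $\psi$.

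Identify $\R^k$ and $\Lambda^p$ with their duals using $\eta$, and put
$$\widehat\psi=(d\omega)^q\wedge\varphi(\dot R^\circ,\dot L^\circ)\in\Lambda^q\R^k\otimes\Sym^rV\otimes\Sym^sU\otimes\Lambda^p .$$
Its Koszul boundary is $\pm q\,(d\omega)^{q-1}\wedge d_0\varphi(\dot R^\circ,\dot L^\circ)$. This vanishes by Lemma \ref{basic}(a) and (\ref{closed}).

The Weyl tensors form an absolutely irreducible $O(n)$-module, and $S_0^2\R^k\otimes\R^{n-k}$ is an absolutely irreducible $O(k)\times O(n-k)$-module, whenever these spaces are nonzero. By Schur's lemma, invariant inner products on $V_2$ and $U_1$ identify $\dot R^\circ$ and $\dot L^\circ$ with nonzero multiples of $w$ and $l$. They therefore identify $\widehat\psi$ with a nonzero multiple of $\psi$. The pairing of $\psi$ with $\widehat\psi$ is thus a nonzero multiple of $\|\psi\|^2$. So $\rho(\alpha)$ is not exact, and neither is $\alpha$. $\Box$

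\section{Appendix.}

\subsection{Proof of Lemma \ref{basic}.}

(a) Along $Y$ the normal coframe $\theta^{a'}$ pulls back to zero. So $R_{ij}-R^\circ_{ij}$ and $L_{aa'}-L^\circ_{aa'}$ are sums of terms containing a factor $\theta_a$, where $a$ is one of the free tangential indices. The first Bianchi identity and the symmetry of $L$ give
$$\theta^a\wedge R_{aj}=\theta^a\wedge R^\circ_{aj}=0,\qquad\theta^a\wedge L_{aa'}=\theta^a\wedge L^\circ_{aa'}=0 .$$
In a basic form, every tangential index is contracted with an index of another factor, since $R_{aa}=0$. We may therefore replace the factors one at a time. The forms $R^\circ_{ij}$ and $L^\circ_{aa'}$, taken in orthonormal frames, are conformally invariant.

(b) Write the ambient connection along $Y$ as $\overline\nabla+\Theta$, where $\Theta$ is the off-diagonal skew matrix of $1$-forms given by $L$. The second Bianchi identity reads $d^{\overline\nabla}R=-[\Theta,R]$. The Codazzi equation says that $d^{\overline\nabla}\Theta$ is the off-diagonal part of $R$. The claim follows by the Leibniz rule.

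(c) It suffices to treat a polynomial of degrees $(r,s)$ in the two tensors, so that $p=q+2r+s$. By Weyl's theorem, it is a linear combination of contractions with $p$ factors $\theta^a$, in which the tangential indices are paired by the metric. Two factors $\theta$ cannot be paired with each other. By the symmetries, a curvature tensor can be paired with at most two of them, and a tensor $L$ or $\nabla\omega_i$ with at most one.

Since $p=q+2r+s$, all these bounds are attained. Each $\nabla\omega_i$ thus yields $d\omega_i$, and each $L$ yields $L_{aa'}$. Each $R$ yields a multiple of $R_{ij}$, by the first Bianchi identity. The same argument applies to $(R^\circ,L^\circ)$. $\Box$

\subsection{Proof of Lemma \ref{euler}.}

Consider $TY$ over the product of $Y$ with any finite-dimensional space of conformal factors $\phi$, with the metric induced by $e^{2\phi}g$. Trivialize it locally by rescaling a fixed orthonormal frame by $e^{-\phi}$. The Levi-Civita forms $\Gamma_{ab}$ of the rescaled metrics define a metric connection. Its curvature is $\overline R+\delta\Gamma$, where $\overline R$ is the intrinsic curvature and
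$$\delta\Gamma_{ab}=\pm(\theta_a\omega_b-\theta_b\omega_a),\qquad\omega_a=\overline\nabla_a\omega .$$
By Chern--Weil theory, the Pfaffian of $\overline R+\delta\Gamma$ is $(d+\delta)$-closed. Let $e_q$ be its component of bidegree $(k-q,q)$. Then $e_{k/2}$ is a nonzero multiple of
$$\epsilon^{a_1\dots a_k}\theta_{a_1}\omega_{a_2}\cdots\theta_{a_{k-1}}\omega_{a_k}.$$
Finally, $d\omega\wedge e_1$ is a multiple of $E^{ab}\omega_a\omega_b\,dA$, where $E^{ab}$ is the Lovelock tensor of degree $k/2-1$ in $\overline R$. This tensor is symmetric by the pair symmetry of $\overline R$, while the $\omega_a$ anticommute. So $d\omega\wedge e_1=0$. $\Box$

\subsection{Proof of Lemma \ref{parts}.}

Let $D^\nu\omega\in\Gamma(S^\nu N^*Y)$ be the $\nu$-th derivative of $\omega$ along normal geodesics. The symmetrized derivatives $\overline\nabla^{(\mu)}D^\nu\omega$ are natural coordinates on the jets of $\omega$ at a point of $Y$. Expand the cochain $c$ in these coordinates for its first argument, and integrate by parts along $Y$. We obtain
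$$c=\sum_\nu\big\langle c_\nu(\omega_2,\dots,\omega_q),D^\nu\omega_1\big\rangle\,dA+d\gamma,$$
with $c_\nu$ and $\gamma$ natural.

Every finite jet occurs on a standard torus $T^k\subset T^n$, with a metric that is flat outside a small ball. The finitely many sections $D^\nu\omega_1$ that appear can be prescribed arbitrarily. Hence each $c_\nu$ vanishes. Now alternate $\gamma$ over its arguments and, if $c\in C$, keep its part of order $k-1$. $\Box$

\subsection{Other signatures.}\label{signature}

Fix signatures for $TY$ and $NY$, and let $\eta$ be the corresponding flat metric. The spaces $C^{p,q}$, the two differentials, the basic forms and the cochains $e_q$ are defined by polynomial formulas in Taylor coefficients. Multiplying suitable coordinates by $\sqrt{-1}$ identifies their complexifications with those in the Riemannian case, up to constant factors in the volume forms.

Proposition \ref{prop} is a statement of linear algebra about these objects. So is the fact that $e_0$ is not the sum of a $\delta$-closed form and a $d$-exact form. Both therefore hold in every signature. The proof of Lemma \ref{parts} is unchanged, since the tori used there are nondegenerate when the ball is small. Theorems \ref{main} and \ref{anom} follow as before.

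\end{document}
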